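\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,bbm,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Defi}[Theo]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbbm{1}}

\title[Gapped PEPS have local boundary Hamiltonians]{Gapped injective PEPS in 2D\\ have local boundary Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Projected Entangled Pair States, Spectral Gap, Entanglement Hamiltonian, Locality Estimates, Complex Time Evolution}
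\subjclass[2010]{82B10, 82B20, 46L60}

\begin{document}

\begin{abstract}
Cirac, Poilblanc, Schuch and Verstraete conjectured that the parent Hamiltonian of a Projected Entangled Pair State (PEPS) is gapped if and only if its boundary Hamiltonian is short range. Rigorous work has so far gone from the boundary to the bulk. We prove the opposite implication for every translation invariant injective PEPS on the square lattice. If the parent Hamiltonian is uniformly gapped on rectangles and L-shaped regions, then its boundary Hamiltonians and its entanglement Hamiltonians have interactions that decay exponentially in operator norm. No smallness or commutativity is assumed. As a consequence we obtain an exact duality: the bulk is gapped if and only if the boundary Hamiltonians decay exponentially and their complex time evolution remains bounded slightly beyond the strip on which it is bounded for every injective PEPS.
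\end{abstract}

\maketitle

\section{Introduction}

Li and Haldane \cite{LH} observed that the reduced state of a gapped two-dimensional ground state resembles a thermal state of a one-dimensional system living on the cut. For Projected Entangled Pair States (PEPS), Cirac, Poilblanc, Schuch and Verstraete \cite{CPSV} identified this system explicitly. Its sites are the virtual legs that cross the cut, and its Hamiltonian is the logarithm of a positive operator obtained by contracting the network. Their numerical results led to the conjecture, recorded as Conjecture 1 in \cite{KLP}, that \emph{the parent Hamiltonian is gapped if and only if the boundary Hamiltonian is short range}.

The known results concern the ``if'' part. Kastoryano, Lucia and P\'erez-Garc\'ia \cite{KLP} deduced a gap from an approximate factorization of boundary states, and verified it for finite range boundary Hamiltonians satisfying a homogeneity condition. P\'erez-Garc\'ia and P\'erez-Hern\'andez \cite{PP} extended this to exponential tails whose rate exceeds eight times the interaction strength, by means of locality estimates for complex time evolution. Boundary factorization has recently been applied to the hexagonal AKLT model \cite{Kas}. In the other direction, a gap is known to make ground space projections almost commute \cite{KL}, and an area law with vanishing topological term makes the edge state close to some local Gibbs state in relative entropy \cite{KB}. Neither fact controls the boundary Hamiltonian itself, which is the logarithm of an operator whose condition number grows exponentially with the length of the boundary.

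In this article we prove the ``only if'' part for translation invariant injective PEPS. Our main result (Theorem \ref{Theo:main}) says that a uniform gap on rectangles and L-shaped regions forces exponential decay of the boundary interactions, in the operator norm sense of \cite{KLP,PP}. It covers both the boundary Hamiltonian used in those papers and the entanglement Hamiltonian of \cite{CPSV}, on rectangles, cylinders and any other region with a bounded number of sides.

The proof has two independent parts. In Section \ref{sec:chains} we study increasing sequences of operator algebras that depend analytically on a complex time, and prove a dimension-free locality estimate for them (Theorem \ref{Theo:chain}). This replaces the series expansions of the logarithm, which are only useful at weak coupling. In Section \ref{sec:peps} we show that the boundary state of a gapped PEPS can be cut in two at bounded cost (Theorem \ref{Theo:split}). Cutting the bulk would cost a factor exponential in the length of the cut. Instead we take several copies of the PEPS and move a branch point across them, which disturbs the system at only one place at a time.

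Both parts are combined in Section \ref{sec:duality}. There we also obtain a boundary condition that is necessary and sufficient for a gap (Theorem \ref{Theo:duality}). It involves neither homogeneity nor a lower bound on the decay rate.

\subsection{Notation and terminology}

For positive invertible operators we write $\rho\approx_K\sigma$ if $K^{-1}\rho\le\sigma\le K\rho$, and we set
\[ \|X\|_\rho:=\|\rho^{1/2}X\rho^{-1/2}\|. \]
This is the operator norm for the inner product $\langle\cdot,\rho\,\cdot\rangle$. It is unchanged when $\rho$ is multiplied by a scalar, and $\|X\|_\sigma\le K\|X\|_\rho$ if $\rho\approx_K\sigma$. For subspaces of a normed space, the \emph{near inclusion} $\cC\subset_\varepsilon\mathcal D$ means that $\dist(X,\mathcal D)\le\varepsilon\|X\|$ for all $X\in\cC$, as in \cite{Chr}. The partial trace and its normalized version are denoted $\Tr$ and $\tr$.

Let $G$ be a Hamiltonian on finitely many edges of the square lattice. We say that $G$ is \emph{$(C,\lambda)$-local} if, up to an additive constant, $G=\sum_Xg_X$ with $g_X=g_X^\dagger$ supported in $X$ and
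\[ \sum_{n\ge0}\Omega_n\,e^{\lambda n}\le C,\qquad \Omega_n:=\sup_x\sum\{\|g_X\|\colon X\ni x,\ \operatorname{diam}X\ge n\}. \]
Diameters refer to the lattice distance. Time evolution is written $\Gamma_G^s(Q)=e^{isG}Qe^{-isG}$. Constants $C$ may increase from line to line.

\section{Locality estimates for analytic chains of algebras}\label{sec:chains}

Fix $0<c<1/4$. We consider the lines $L_0=\{\re z=0\}$ and $L_1=\{\re z=1/2\}$, and the strips
\[ S=\{-c<\re z<1/2+c\},\qquad S'=\{-c/2\le\re z\le1/2+c/2\}. \]

\begin{Defi}\label{Defi:chain}
An \emph{analytic chain} with parameters $(K,\mu,c)$ in a unital C$^\ast$-algebra $\cB$ is a family
\[ \cC_k(z)=u_k(z)\,\cA_k\,u_k(z)^{-1},\qquad k\ge0,\ z\in S, \]
where the $\cA_k$ are unital C$^\ast$-subalgebras, the $u_k:S\to\cB$ are holomorphic, and
\begin{enumerate}
\item[(i)] $\|u_k(z)^{\pm1}\|\le K$,
\item[(ii)] $\cC_k(z)\subset\cC_{k+1}(z)$,
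\item[(iii)] $\cC_k(z)^\dagger\subset_{Ke^{-\mu r}}\cC_{k+r}(z)$ for all $r\ge0$ and $z\in L_0\cup L_1$.
\end{enumerate}
\end{Defi}

The example to keep in mind is $\cC_k(z)=\rho^z\cA_k\rho^{-z}$, with $\cA_k$ the algebra of a ball of radius $k$ in a spin chain. Condition (iii) then says that conjugation by $\rho$ is quasi-local, and we want to deduce the same for $\rho^z$.

\subsection{A reflection principle}

We will use two classical theorems. The first, by Kadison and Sakai \cite{Kad,Sak}, states that every derivation of a von Neumann algebra is inner. The second is the operator Fej\'er--Riesz theorem \cite{Ros,DR}: an operator-valued trigonometric polynomial $J$ that is positive and invertible on the unit circle can be written there as $F^\dagger F$, where $F$ is a polynomial invertible on the closed disk. The factor is unique if we require $F(0)\ge0$. By uniqueness and the bicommutant theorem, $F$ takes values in any von Neumann algebra containing the values of $J$.

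\begin{Prop}\label{Prop:reflection}
For an analytic chain, the norm closure $\cC(z)$ of $\bigcup_k\cC_k(z)$ does not depend on $z\in S$.
\end{Prop}

\begin{proof}
Let $\cN(z)$ be the weak$^\ast$ closure of $\cC(z)$ in the von Neumann algebra $\cM=\cB^{\ast\ast}$. By Hahn--Banach, $\cN(z)\cap\cB=\cC(z)$, so it suffices to show that $\cN(z)$ equals $\cN:=\cN(0)$. By (iii), $\cN(z)$ is a von Neumann algebra when $z\in L_0\cup L_1$.

\medskip\noindent\textbf{Step I}: \emph{There is a holomorphic invertible $v:S\to\cM$ with $v(0)=\one$ such that $\cN(z)=v(z)\,\cN\,v(z)^{-1}$, and $\|v(z)^{\pm1}\|\le e^{C|z|}$ on $S'$.}

By Cauchy's estimates, the functions $W_k=u_k'u_k^{-1}$ are uniformly bounded on closed substrips. Let $W$ be their pointwise weak$^\ast$ limit along a free ultrafilter. It is holomorphic with the same bounds. Define $v$ by $v'=Wv$ and $v(0)=\one$.

For $X\in\cC_j(z)$ and $k\ge j$, conjugation by
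\[ u_k(z+\eta)\,u_k(z)^{-1}=\one+\eta W_k(z)+O(\eta^2) \]
sends $X$ into $\cC_k(z+\eta)$. The error is uniform in $k$ and locally uniform in $z$. The distance to a weak$^\ast$ closed subspace is weak$^\ast$ lower semicontinuous, so
\[ \dist\big(X+\eta[W(z),X],\,\cN(z+\eta)\big)\le C|\eta|^2\|X\|. \]
This extends to all $X\in\cN(z)$, since the unit ball of $\cC(z)$ is weak$^\ast$ dense in that of $\cN(z)$ by Goldstine's theorem. Hence $\widetilde\cN(z):=v(z)^{-1}\cN(z)v(z)$ satisfies $\widetilde\cN(z)\subset_{C|\eta|^2}\widetilde\cN(z+\eta)$ locally uniformly. Subdividing a segment into $n$ parts and letting $n\to\infty$, we see that $\widetilde\cN$ is constant.

\medskip\noindent\textbf{Step II}: \emph{For $\zeta\in L_0\cup L_1$, the operator $h(\zeta):=\log\big(v(\zeta)^\dagger v(\zeta)\big)$ is the sum of a self-adjoint element of $\cN$ and one of the relative commutant $\cN^c=\cN'\cap\cM$.}

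This argument goes back to Gardner \cite{Gar}. As $v\cN v^{-1}$ is self-adjoint, conjugation by $e^h$ preserves $\cN$. This conjugation is the exponential of the operator $[h,\cdot\,]$ on $\cM$, which has real spectrum. By Runge's theorem, $[h,\cdot\,]$ is a norm limit of polynomials in its exponential, so it also preserves $\cN$. By the Kadison--Sakai theorem there is $b\in\cN$ with $h-b\in\cN^c$, and we may replace $b$ by its real part.

\medskip\noindent\textbf{Step III}: \emph{$\cN(z)$ is self-adjoint whenever $0<\re z<1/2$.}

Let $\varepsilon,R>0$, and let $\theta:L_0\cup L_1\to[0,1]$ be continuous, compactly supported and equal to one for $|\zeta|\le R$. We identify the strip between the two lines conformally with the disk, so that $\theta h$ is continuous on the circle. Using a partition of unity and Step II, we approximate $\theta h$ uniformly by $h_1+h_2$, where $h_1$ and $h_2$ are continuous self-adjoint functions with values in $\cN$ and $\cN^c$. Next we approximate $e^{h_1}$ and $e^{h_2}$ by their Fej\'er means and factor these as $F_1^\dagger F_1$ and $F_2^\dagger F_2$. The function $F=F_1F_2$ is holomorphic, bounded together with its inverse, and satisfies $F\cN F^{-1}=\cN$. If the approximations are good enough, then $F^\dagger F\approx_{e^\varepsilon}e^{\theta h}$ on the two lines.

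Put $\Phi=vF^{-1}$. Then $\cN(z)=\Phi(z)\,\cN\,\Phi(z)^{-1}$ and
\[ 2\log\|\Phi(\zeta)^{\pm1}\|\le\varepsilon+C|\zeta|\,(1-\theta(\zeta)),\qquad\zeta\in L_0\cup L_1. \]
The functions $\log\|\Phi^{\pm1}\|$ are subharmonic and grow at most linearly, so they are bounded by their Poisson integrals. The Poisson kernel of the strip decays exponentially. Thus for fixed $z$ the operator $P=\Phi(z)\Phi(z)^\dagger$ tends to $\one$ in norm as $\varepsilon\to0$ and $R\to\infty$. Since $P\,\cN(z)^\dagger P^{-1}=\cN(z)$, the claim follows.

\medskip\noindent\textbf{Step IV}: Let $X\in\cN$ and $J=v(w)^\dagger v(z)$. The classes of $JXJ^{-1}$ and $J^{-1}XJ$ in $\cM/\cN$ are holomorphic in $z$ and antiholomorphic in $w$. By Step III they vanish on an open part of the diagonal $z=w$, so they vanish identically. Taking $w=0$ gives $\cN(z)=\cN$.
\end{proof}

Conjugating by $u_k(z)u_k(w)^{-1}$ we also see that
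\begin{equation}\label{eq:lip}
\cC_k(w)\subset_{C|z-w|}\cC_k(z),\qquad z,w\in S'.
\end{equation}

\begin{Coro}\label{Coro:uniform}
Given $\varepsilon,R>0$, there is $r=r(\varepsilon,R,K,\mu,c)$ such that every analytic chain with parameters $(K,\mu,c)$ satisfies $\cC_k(w)\subset_\varepsilon\cC_{k+r}(z)$ for all $k$ and all $z,w\in S'$ with $|z-w|\le R$.
\end{Coro}

\begin{proof}
Shifts of the index and vertical translations preserve the parameters. By \eqref{eq:lip} and compactness, it therefore suffices to treat $k=0$ and a fixed pair $z,w$. If the claim failed, there would be chains in algebras $\cB^{(n)}$ and elements $X_n\in\cC_0^{(n)}(w)$ of norm one with $\dist(X_n,\cC_n^{(n)}(z))>\varepsilon$. These chains define an analytic chain in the $\ell^\infty$-product of the $\cB^{(n)}$. By Proposition \ref{Prop:reflection}, the element $(X_n)_n$ lies within $\varepsilon$ of $\cC_r(z)$ for some $r$. Any coordinate $n\ge r$ gives a contradiction.
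\end{proof}

\subsection{Exponential estimate}

We now turn this qualitative statement into an exponential one.

\begin{Theo}\label{Theo:chain}
Consider an analytic chain in a matrix algebra $\cB$, with $\cA_k=\cB$ for large $k$. There are $C,\nu>0$, depending only on $(K,\mu,c)$, such that
\[ \cC_k(w)\subset_{Ce^{-\nu r}}\cC_{k+r}(z) \]
for all $k,r\ge0$ and all $z,w\in S'$ with $|z|,|w|\le1$.
\end{Theo}

\begin{proof}
Conjugating the trace-preserving conditional expectation onto $\cA_l$ by $u_l(z)$ gives an idempotent $e_l(z):\cB\to\cB$ with range $\cC_l(z)$. It is holomorphic on $S$ and has norm at most $K^4$. Its reflection
\[ f_l(z)X:=\big(e_l(1-\bar z)X^\dagger\big)^\dagger \]
is holomorphic for $1/2-c<\re z<1+c$. We regard both as functions on parts of the cylinder $\mathbb C/\mathbb Z$. On $L_0\cup L_1$ the range of $f_l(z)$ is $\cC_l(z)^\dagger$. By (iii) and the three lines theorem,
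\begin{equation}\label{eq:seam}
\|(1-e_{l+r})f_l\|+\|(1-f_{l+r})e_l\|\le Ce^{-\mu r/2}
\end{equation}
on the set $B$ of points within distance $c/2$ of these lines.

We may assume $k=0$. Suppose first that $|w-1/4|\le1/8$, take $X\in\cC_0(w)$ of norm one, and set
\[ \Psi(z)=\frac{X}{\sin\pi(z-w)},\qquad a_l=\sup_{z\in S'\setminus\{w\}}\dist(\Psi(z),\cC_l(z)). \]
By \eqref{eq:lip}, $a_l\le a_0\le C$. For $0<\nu\le\mu/8$ to be chosen, let $M=\max(1,\sup_le^{\nu l}a_l)$, which is finite, and put $m_l=Me^{-\nu l}$. The constants below do not depend on $\nu$. We claim that on $B$
\begin{equation}\label{eq:jump}
\|(e_l-f_l)\Psi\|\le Cm_l,\qquad\|(1-e_{l+r})f_l\Psi\|\le Ce^{-\mu r/4}m_l.
\end{equation}
Indeed, taking differences of best approximations we can write $\Psi=\sum_{j=0}^lY_j+Y'$ with $Y_j\in\cC_j$, $\|Y_j\|\le Cm_j$ and $\|Y'\|\le m_l$. By \eqref{eq:seam}, the term $(e_l-f_l)Y_j=(1-f_l)Y_j$ has norm at most $Ce^{-\mu(l-j)/2}m_j$. The term $(1-e_{l+r})f_lY_j$ obeys both this bound and the bound $Ce^{-\mu r/2}m_j$, hence also their geometric mean. Summing over $j$ and adding the contribution of $Y'$ proves \eqref{eq:jump}.

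Let $\chi$ be a smooth function of $\re z$ on the cylinder, equal to one for $0\le\re z\le1/2$ and supported in $S'$. The function
\[ E_l=\Psi-\chi\,e_l\Psi-(1-\chi)f_l\Psi \]
is smooth and bounded, because $(1-e_l(w))X=0$ removes the pole. It satisfies $E_l(z+1)=-E_l(z)$, and $\bar\partial E_l=-(\bar\partial\chi)(e_l-f_l)\Psi$ is supported in $B$. A bounded antiperiodic entire function vanishes, so
\[ E_l(z)=\int_B\frac{\bar\partial E_l(\zeta)}{\sin\pi(z-\zeta)}\,dA(\zeta), \]
where $dA$ is the area measure. The kernel is integrable, and its integral over $|z-\zeta|>R$ is at most $Ce^{-R}$.

By \eqref{eq:jump}, $\bar\partial E_l(\zeta)$ has norm at most $Cm_l$ and lies within $Ce^{-\mu r/4}m_l$ of $\cC_{l+r}(\zeta)$. Likewise, for $z\in S'$ the operator $\Psi(z)-E_l(z)$ lies within $Ce^{-\mu r/4}m_l$ of $\cC_{l+r}(z)$. If $r$ is at least the number given by Corollary \ref{Coro:uniform}, we conclude that
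\[ a_{l+2r}\le C\big(\varepsilon+e^{-R}+e^{-\mu r/4}\big)\,m_l. \]
Choose $\varepsilon,R,r$ so that the right-hand side is at most $m_l/4$, and then $\nu$ with $e^{2r\nu}\le2$. We obtain $e^{\nu l}a_l\le M/2$ for $l\ge2r$. Hence $M\le\max(1,2a_0)\le C$.

This proves $\|(1-e_r(z))e_0(w)\|\le Ce^{-\nu r}$ for $z$ as in the statement and $|w-1/4|\le1/8$. The operator is holomorphic and bounded in $w\in S$. The two-constants theorem extends the bound, with a smaller $\nu$, to all $w\in S'$ with $|w|\le1$.
\end{proof}

\section{Boundary states of gapped PEPS}\label{sec:peps}

\subsection{Basics}

Fix an injective tensor $T:(\mathbb C^D)^{\otimes4}\to\mathbb C^d$. We work on a torus $\mathbb T=(\mathbb Z/N\mathbb Z)^2$ with $N\ge3$, and regard finite subsets of $\mathbb Z^2$ as subsets of a large torus. Each vertex carries a copy of $T$ and four \emph{legs} $\mathbb C^D$, one for each incident edge.

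For $\Lambda\subset\mathbb T$, let $\partial\Lambda$ be the set of edges leaving $\Lambda$, identified with the corresponding open legs. We place the maximally entangled state $\omega$ on every edge inside $\Lambda$ and apply $T$ at every vertex. This defines an injective map $V_\Lambda:\cH_{\partial\Lambda}\to\cH_\Lambda$. The \emph{parent Hamiltonian} is $H_\Lambda=\sum_{e\subset\Lambda}h_e$, where $h_e$ projects onto the orthogonal complement of the range of $V_e$. Its kernel $\cG_\Lambda$ is the range of $V_\Lambda$.

As in \cite{KLP,PP}, the \emph{boundary state} and the \emph{boundary Hamiltonian} are given by
\[ \rho_{\partial\Lambda}=V_\Lambda^\dagger V_\Lambda=\exp(2G_{\partial\Lambda}). \]
Through the isometry $V_\Lambda\rho_{\partial\Lambda}^{-1/2}$, the reduced state on $\Lambda$ of the PEPS on $\mathbb T$ is proportional to
\[ \rho_{\partial\Lambda}^{1/2}\,\sigma_{\partial\Lambda}\,\rho_{\partial\Lambda}^{1/2}=:\exp(-E_{\partial\Lambda}), \]
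where $\sigma_{\partial\Lambda}$ is the transpose of the boundary state of $\mathbb T\setminus\Lambda$. The operator $E_{\partial\Lambda}$ is the \emph{entanglement Hamiltonian} of \cite{CPSV}.

\begin{Defi}
A finite subset of $\mathbb Z^2$ is \emph{L-shaped} if it is a rectangle with a possibly empty rectangle removed from one corner. The PEPS is \emph{gapped} if there is $\gamma>0$ such that $H_\Lambda$ has no spectrum in $(0,\gamma)$ for any L-shaped $\Lambda$. A set $\Lambda$ is an \emph{$m$-region} if there are $m$ horizontal or vertical lines of the dual lattice such that every edge of $\partial\Lambda$ crosses one of them.
\end{Defi}

The projection onto the range of $T$ at a vertex commutes with every $h_e$, and on its kernel the adjacent terms equal one. We can therefore assume that $T$ is invertible. For an operator $a$ on some legs, let $\tilde a$ be the physical operator obtained by conjugating $a$ with the tensors at the vertices involved. If $X$ acts on $n$ open legs, then $V_\Lambda X=\tilde XV_\Lambda$. With $\kappa=\|T\|\|T^{-1}\|$ and $\rho=\rho_{\partial\Lambda}$, this gives
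\begin{equation}\label{eq:local}
\kappa^{-n}\|X\|\le\|X\|_{\rho^{\pm1}}\le\kappa^n\|X\|.
\end{equation}
Here we have also used $\|X\|_{\rho^{-1}}=\|X^\dagger\|_\rho$ and the three lines inequality $\|X\|^2\le\|X\|_\rho\|X\|_{\rho^{-1}}$.

In the rest of this section the PEPS is gapped, and constants depend only on $T$ and $m$.

\subsection{Branched covers}

We use the geometry of the replica trick \cite{CC}. A \emph{wiring} of $\mathbb T\times\{1,2,3\}$ consists of three \emph{bonds} over each edge of $\mathbb T$, joining the three sheets according to a permutation. A plaquette is a \emph{branch point} if the product of the permutations around it is not the identity.

A \emph{cover} of $\Lambda$ is the part lying over $\Lambda$ of a wiring with at most four branch points. It carries the parent Hamiltonian $H=\sum_bh_b$, with one term for each bond. Its kernel $\cG$ is obtained by placing $\omega$ on all bonds, and $P$ denotes the projection onto $\cG$. Distances are measured in $\mathbb T$.

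\begin{Lemm}\label{Lemm:cover}
The covers of $m$-regions have a uniform spectral gap. Moreover, there are $C,\eta>0$ such that operators $A,B$ with supports at distance $r$ satisfy
\begin{equation}\label{eq:cluster}
\|PA(\one-P)BP\|\le Ce^{-\eta r}\|A\|\|B\|.
\end{equation}
\end{Lemm}

\begin{proof}
Fix $\ell$ with $6/(\ell-1)\le\gamma/2$. We may assume $N$ is large, since each $N$ gives finitely many covers. To the $m$ lines we add a horizontal and a vertical line through each branch point. Take the $2\ell$-neighborhoods of the vertical lines and fill in the gaps of width at most $\ell$ between them, obtaining vertical bands. Define horizontal bands in the same way. Let $Q$ be the set of vertices lying in bands of both kinds. Its size is bounded. Let $H_0$ be the sum of those $h_b$ that do not touch $Q$.

Let $W$ be an $\ell\times\ell$ square. Either $W$ meets none of the lines and $W\setminus Q$ is L-shaped, or $W\setminus Q$ is a possibly empty rectangle meeting lines of one direction only. In both cases the wiring over $W\setminus Q$ becomes trivial after relabeling sheets, and the components of $\Lambda\cap W\setminus Q$ are L-shaped. Hence the part $H_W$ of $H_0$ over $W$ satisfies $H_W^2\ge\gamma H_W$.

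We now follow Knabe \cite{Kna}. Every bond lies over $n=\ell(\ell-1)$ squares. Two bonds lie over at most $n$ common squares, and over at least $n-\ell$ if they share a vertex. We have $h_bh_{b'}\ge0$ for disjoint bonds, and $h_bh_{b'}+h_{b'}h_b\ge-h_b-h_{b'}$ in general. Each bond meets at most six others, so
\[ nH_0^2\ge\sum_WH_W^2-6\ell H_0\ge(n\gamma-6\ell)H_0. \]
Thus $H_0$ has gap at least $\gamma/2$. Let $P_0$ be the projection onto its kernel.

For each omitted bond $b$, let $p_b$ be the projection onto $\omega$ on its two legs, and let $p=\prod_b\tilde p_b$. This idempotent has bounded norm and maps $\ker H_0$ into $\cG$. Since $\one-\tilde p_b=(\one-\tilde p_b)h_b$, every vector $\psi$ satisfies
\[ \dist(\psi,\cG)\le\|(\one-p)\psi\|+\|p\|\,\|(\one-P_0)\psi\|\le C\langle\psi,H\psi\rangle^{1/2}. \]
So $H$ has a uniform gap $\gamma'$.

Finally, arrange the bonds in seven layers of disjoint bonds, and let $L=\prod_b(\one-h_b)$ in that order. The detectability lemma \cite{AAV} gives $\|L-P\|^2\le(1+\gamma'/36)^{-1}$. If $7j<r$, then $PAL^jBP=PABP$: the factors outside the light cone of $B$ are absorbed by the right $P$, and the others by the left one. Thus $PA(\one-P)BP=PA(L-P)^jBP$ for such $j\ge1$, which proves \eqref{eq:cluster}.
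\end{proof}

Next we show that ground states cannot be distinguished locally. This property is usually assumed in addition to the gap, see \cite{CMPS}. For an $m$-region, let $d(v)$ be the distance from $v$ to the nearest of its $m$ lines.

\begin{Lemm}\label{Lemm:ltqo}
There are $C,\eta>0$ with the following property. If $O=O^\dagger$ is supported over a vertex $v$ in a cover of an $m$-region $\Lambda$, then the spectrum of $POP|_\cG$ has diameter at most $Ce^{-\eta d(v)}\|O\|$.
\end{Lemm}

\begin{proof}
Let $\|O\|=1$. We add the vertices of $\mathbb T\setminus\Lambda$ in lexicographic order, keeping the wiring. All intermediate sets are $(m+5)$-regions. At the end there are no open legs, so the ground space is one-dimensional and the spectrum is a point.

Consider the addition of a vertex $w$. Let $\cG$ be the previous ground space tensored with the sites over $w$, let $P$ be its projection, and let $\cG'\subset\cG$ be the new ground space. On the legs of the new bonds take an orthonormal basis $(\xi_i)$, with $\xi_1$ the product of the states $\omega$, and put $a_i=|\xi_1\rangle\langle\xi_i|$. Then $\tilde a_i$ maps $\cG$ into $\cG'$.

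Let $\psi\in\cG$ be a unit eigenvector of $POP$ with eigenvalue $t$. Since $\sum_ia_i^\dagger a_i=\one$, some $\phi=\tilde a_i\psi$ has norm at least $1/C$. If $\dist(v,w)>1$, then $\tilde a_i$ commutes with $O$ and
\[ (POP-t)\phi=P\tilde a_i(\one-P)O\psi. \]
By \eqref{eq:cluster}, the expectation of $O$ in the normalized vector $\phi\in\cG'$ is within $Ce^{-\eta\dist(v,w)}$ of $t$. Hence this step decreases the diameter of the spectrum by at most $Ce^{-\eta\dist(v,w)}$, a bound which is trivial if $\dist(v,w)=1$. We conclude by summing over $w\notin\Lambda$ and halving $\eta$.
\end{proof}

\subsection{Cutting the boundary state}

Fix an $m$-region $\Lambda$ and a vertex $x$. Let $U_k$ be the ball of radius $k$ around $x$ in the graph distance, empty for $k<0$. Let $I_k\subset\partial\Lambda$ consist of the edges with an endpoint in $U_k$, and let $\cA_k$ be the algebra of these legs. A sphere meets each row and each column in at most two vertices. Therefore, for every $\eta>0$,
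\begin{equation}\label{eq:count}
|I_{k+1}\setminus I_k|\le C,\qquad\sum_{v\in U_{k+1}\setminus U_k}e^{-\eta d(v)}\le C_\eta.
\end{equation}

\begin{Theo}\label{Theo:split}
There are $K,\mu>0$ such that $\rho=\rho_{\partial\Lambda}$ has the following property. For every $k\ge0$ there is a positive operator $\rho^{[k]}\approx_K\rho$ which is a tensor product between $I_k$ and $\partial\Lambda\setminus I_k$. Moreover, for every $r\ge0$, both $\rho^{-1}\rho^{[k]}$ and its inverse are within $Ke^{-\mu r}$, in the norm $\|\cdot\|_\rho$, of operators supported in $I_{k+r}\setminus I_{k-r}$.
\end{Theo}

\begin{proof}
Normalize $V_\Lambda$ so that $\Tr\rho=1$. It suffices to treat $r\ge3$. The argument is split into four steps.

\medskip\noindent\textbf{Step I}: \emph{Moving the branch points.}
The edges leaving a ball form a union of cycles of the dual lattice. Following these cycles one after another, list the edges leaving $U_{k-r}$ or $U_{k+r}$ as $e_1,\dots,e_p$, and those leaving $U_k$ as $e'_1,\dots,e'_q$. Let $v_i$ and $v'_j$ be their outer endpoints. Let $s_i$ exchange sheets $1$ and $2$ on the leg of $v_i$ along $e_i$. Let $s'_j$ exchange sheets $1$ and $3$ on the leg of $v'_j$ along $e'_j$. If the endpoint is not in $\Lambda$, the operator is the identity. Define
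\[ V_{ij}=\tilde s_1\cdots\tilde s_i\;\tilde s'_1\cdots\tilde s'_j\;V_\Lambda^{\otimes3},\qquad \varrho_{ij}=V_{ij}^\dagger V_{ij}. \]
The exchanges act on different legs, so they commute. The range of $V_{ij}$ is the ground space of a cover of $\Lambda$, since each of the two partial lists produces at most two branch points.

A complete list amounts to a relabeling. Indeed, compose $s_1\cdots s_p$ with the exchange of sheets $1$ and $2$ at all vertices inside $U_{k-r}$ or outside $U_{k+r}$. The latter acts unitarily on the physical space. The composition exchanges the sheets on all legs of those edges that meet $U_{k-r}$ or miss $U_{k+r}$, so it fixes the states on the bonds. Arguing in the same way for the second list, we find
\begin{equation}\label{eq:relabel}
\varrho_{pj}=\Sigma\,\varrho_{0j}\,\Sigma,\qquad\varrho_{0q}=\Sigma'\rho^{\otimes3}\,\Sigma'.
\end{equation}
Here $\Sigma$ exchanges sheets $1,2$ on the open legs outside $I_{k+r}\setminus I_{k-r}$, and $\Sigma'$ exchanges sheets $1,3$ on $I_k$.

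\medskip\noindent\textbf{Step II}: \emph{The total cost is bounded.}
The operators $O_i=\tilde s_i^\dagger\tilde s_i$ and $O'_j=\tilde s_j'^{\,\dagger}\tilde s'_j$ lie between $C^{-1}$ and $C$, and $\varrho_{i+1,j}=V_{ij}^\dagger O_{i+1}V_{ij}$. By Lemma \ref{Lemm:ltqo}, $\varrho_{i+1,j}$ is comparable to a scalar multiple of $\varrho_{ij}$ with constant $\exp(Ce^{-\eta d(v_{i+1})})$. The same holds for steps in $j$. By \eqref{eq:count} the product of these constants is bounded, whence
\begin{equation}\label{eq:harnack}
\varrho_{ij}\approx_C(\Tr\varrho_{ij})\,\rho^{\otimes3}.
\end{equation}
In particular, all norms $\|\cdot\|_{\varrho_{ij}}$ are uniformly equivalent to $\|\cdot\|_\ast:=\|\cdot\|_{\rho^{\otimes3}}$.

We define $\rho^{[k]}=\Tr_{23}\varrho_{0q}$. By \eqref{eq:relabel} it is the product of the marginals of $\rho$ on $I_k$ and on its complement. By \eqref{eq:harnack}, $\rho^{[k]}\approx_C\rho$.

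\medskip\noindent\textbf{Step III}: \emph{The operator $R=\varrho_{00}^{-1}\varrho_{0q}$ satisfies $\|\Sigma R\Sigma-R\|_\ast\le Ce^{-\eta r/4}$.}
Let $Z_{ij}=\varrho_{ij}^{-1}\varrho_{i,j+1}$, and let $P$ project onto the range of $V_{ij}$. Then $PO'_{j+1}V_{ij}=V_{ij}Z_{ij}$. Inserting this in $\varrho_{i+1,j+1}=V_{ij}^\dagger O_{i+1}O'_{j+1}V_{ij}$ gives
\[ Z_{i+1,j}-Z_{ij}=\varrho_{i+1,j}^{-1}\,V_{ij}^\dagger O_{i+1}(\one-P)O'_{j+1}V_{ij}. \]
By \eqref{eq:cluster}, this has $\ast$-norm at most $C\exp(-\eta\dist(v_{i+1},v'_{j+1}))$. Summing over $i$ yields $\|Z_{pj}-Z_{0j}\|_\ast\le Ce^{-\eta r/2}$.

On the other hand, $Z_{0j}$ is within $Ce^{-\eta d(v'_{j+1})}$ of a scalar by Lemma \ref{Lemm:ltqo}. We also have $Z_{pj}=\Sigma Z_{0j}\Sigma$ and $\|\Sigma\|_\ast\le C$, by \eqref{eq:relabel} and \eqref{eq:harnack}. The geometric mean of the two resulting bounds is
\[ \|Z_{pj}-Z_{0j}\|_\ast\le Ce^{-\eta r/4}\,e^{-\eta d(v'_{j+1})/2}. \]
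Now we use the telescopic sum
\[ \Sigma R\Sigma-R=\sum_{j=0}^{q-1}\big(\varrho_{p0}^{-1}\varrho_{pj}\big)\,(Z_{pj}-Z_{0j})\,\big(\varrho_{0,j+1}^{-1}\varrho_{0q}\big). \]
By \eqref{eq:harnack}, the product of the norms of the outer factors is at most $C\Tr\varrho_{0j}/\Tr\varrho_{0,j+1}\le C$. The claim follows from \eqref{eq:count}.

\medskip\noindent\textbf{Step IV}: The map $\mathcal E(Y)=\Tr_{23}[(\one\otimes\rho\otimes\rho)Y]$ is a contraction from $\|\cdot\|_\ast$ to $\|\cdot\|_\rho$, and $\mathcal E(R)=\rho^{-1}\rho^{[k]}$. Since $R$ acts trivially on sheet $2$, the operator $\mathcal E(\Sigma R\Sigma)$ is supported in $I_{k+r}\setminus I_{k-r}$. By Step III it is the required approximation. As $\|(\rho^{-1}\rho^{[k]})^{-1}\|_\rho\le C$, for $r$ larger than a constant this approximation is invertible, and its inverse approximates $(\rho^{-1}\rho^{[k]})^{-1}$ with an error of the same order. For the remaining $r$ we enlarge $K$.
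\end{proof}

We say that a positive operator on $\cH_{\partial\Lambda}$ \emph{splits} if it satisfies \eqref{eq:local} and the conclusion of Theorem \ref{Theo:split}. This property is preserved by complex conjugation. It is also preserved by inversion, because $\|X^\dagger\|_{\rho^{-1}}=\|X\|_\rho$. The complement of $\Lambda$ is an $m$-region with the same sets $I_k$. Hence $\one$, $\rho_{\partial\Lambda}$ and $\sigma_{\partial\Lambda}^{-1}$ all split.

\section{Bulk-boundary duality}\label{sec:duality}

\subsection{From boundary states to analytic chains}

\begin{Prop}\label{Prop:bridge}
Let $\rho_0$ and $\rho_1$ split, and put $\tau=\rho_0^{-1/2}\rho_1\rho_0^{-1/2}$ and $\Theta(z)=\tau^z\rho_0^{1/2}$. Then $\cC_k(z)=\Theta(z)\cA_k\Theta(z)^{-1}$ is an analytic chain, with parameters depending only on $m$ and the splitting constants.
\end{Prop}

\begin{proof}
Define $\Theta_k$ in the same way from $\rho_0^{[k]}$ and $\rho_1^{[k]}$, and let $u_k=\Theta\Theta_k^{-1}$. Since $\Theta_k(z)$ is a tensor product, $\cC_k(z)=u_k(z)\cA_ku_k(z)^{-1}$. Condition (ii) of Definition \ref{Defi:chain} is clear.

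If $w$ is the mirror image of $z$ in $L_i$, then
\begin{equation}\label{eq:mirror}
\Theta(w)^\dagger\Theta(z)=\rho_i,\qquad\Theta_k(w)^\dagger\Theta_k(z)=\rho_i^{[k]}.
\end{equation}
Taking $w=z$ gives $\|u_k^{\pm1}\|\le K^{1/2}$ on both lines, and hence between them. For $X$ supported on $n$ legs and $w$ between the lines, \eqref{eq:local} and the three lines theorem give
\begin{equation}\label{eq:interp}
\|\Theta(w)X\Theta(w)^{-1}\|\le\kappa^{4n\dist(w,L_i)}\,\|X\|_{\rho_i}.
\end{equation}
Let $Y_k=\rho_i^{-1}\rho_i^{[k]}$. By the splitting property and \eqref{eq:count}, each of $Y_k^{\pm1}$ is a sum of operators $X_r$ supported on at most $C(r+1)$ legs, with $\|X_r\|_{\rho_i}\le Ce^{-\mu r}$. By \eqref{eq:interp} there is $c>0$ such that $\Theta(w)Y_k^{\pm1}\Theta(w)^{-1}$ is bounded when $w$ lies between the lines and $\dist(w,L_i)\le c$. For the mirror image $z$ of such a point, \eqref{eq:mirror} yields
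\[ u_k(z)^\dagger=u_k(w)^{-1}\;\Theta(w)Y_k^{-1}\Theta(w)^{-1}. \]
This proves (i).

For (iii), let $z\in L_i$ and $X\in\cA_k$. The adjoint of $\Theta X\Theta^{-1}$ is $\Theta X^\sharp\Theta^{-1}$, where $X^\sharp=\rho_i^{-1}X^\dagger\rho_i$. The map $\sharp$ preserves $\|\cdot\|_{\rho_i}$. Put $l=k+r$. The operator $Y_l$ is within $Ke^{-\mu r}$ of one that commutes with $\cA_k$, so
\[ \|Y_lXY_l^{-1}-X\|_{\rho_i}\le Ce^{-\mu r}\|X\|_{\rho_i}. \]
It remains to observe that $(Y_lXY_l^{-1})^\sharp=(\rho_i^{[l]})^{-1}X^\dagger\rho_i^{[l]}$ belongs to $\cA_l$.
\end{proof}

\subsection{Main result}

\begin{Theo}\label{Theo:main}
Consider a gapped, translation invariant, injective PEPS on the square lattice. For every $m$ there are $C,\lambda,\delta>0$ such that for every torus and every $m$-region $\Lambda$ in it:
\begin{enumerate}
\item[(i)] The boundary Hamiltonian $G_{\partial\Lambda}$ and the entanglement Hamiltonian $E_{\partial\Lambda}$ are $(C,\lambda)$-local.
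\item[(ii)] $\|\Gamma^s_{G_{\partial\Lambda}}(a)\|\le C\|a\|$ whenever $a$ acts on one leg and $|\im s|\le1+\delta$.
\end{enumerate}
\end{Theo}

\begin{proof}
Let $a$ have norm one and act on a leg $y$. Center the balls $U_k$ at an endpoint of $y$, so that $a\in\cA_0$. Write $\rho=\rho_{\partial\Lambda}$. We apply Proposition \ref{Prop:bridge} to the pairs
\[ (\rho_0,\rho_1)=(\one,\rho)\qquad\text{and}\qquad(\rho_0,\rho_1)=(\rho,\sigma_{\partial\Lambda}^{-1}), \]
for which $\log\tau$ equals $2G_{\partial\Lambda}$ and $E_{\partial\Lambda}$ respectively.

Theorem \ref{Theo:chain} for the first pair, at the points $0$ and $1/2$, gives near inclusions in both directions between the sequences $\cA_k$ and $\rho^{1/2}\cA_k\rho^{-1/2}$. The latter is the sequence $\cC_k(0)$ of the second pair. Composing near inclusions, we get for both pairs and some $\nu>0$
\[ \cA_k\subset_{Ce^{-\nu r}}\cC_{k+r}(0),\qquad\cC_k(z)\subset_{Ce^{-\nu r}}\cA_{k+r}\quad(z\in S',\ |z|\le1). \]
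By the first relation, $a=\sum_kX_k$ with $X_k\in\cC_k(0)$ and $\|X_k\|\le Ce^{-\nu k}$. By \eqref{eq:interp} there is $c'>0$ such that $\tau^zX_k\tau^{-z}\in\cC_k(z)$ has norm at most $Ce^{-\nu k/2}$ when $|z|\le c'$ and $\re z\ge0$. For these $z$, the second relation shows that
\[ \|\tau^za\tau^{-z}\|\le C,\qquad\dist(\tau^za\tau^{-z},\cA_r)\le Ce^{-\nu r/2}. \]
Taking adjoints extends this to the whole disk $|z|\le c'$. By Cauchy's formula, $[\log\tau,a]$ obeys the same bounds. So does
\[ (1-\tr_y)\log\tau=\int[\log\tau,a]\,a^\dagger\,da, \]
where the integral is over the unitaries of the leg $y$.

Enumerate the legs as $y_1,y_2,\dots$ and write
\[ \log\tau=\tr(\log\tau)+\sum_jG_j,\qquad G_j=\tr_{y_1\cdots y_{j-1}}(1-\tr_{y_j})\log\tau. \]
Partial traces increase neither norms nor supports, so $G_j$ satisfies the above bounds around $y_j$. Tracing out the complements of successive balls and taking differences, we write $G_j=\sum_rg_{j,r}$. Here $g_{j,r}$ is self-adjoint, supported within distance $r+1$ of $y_j$, and of norm at most $Ce^{-\nu r/2}$. Balls grow polynomially, so (i) follows for any $\lambda<\nu/4$.

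For (ii) we use the first pair, for which
\[ \rho^za\rho^{-z}=u_0(z)\,(\rho^{[0]})^za\,(\rho^{[0]})^{-z}\,u_0(z)^{-1}. \]
The tensor factor of $\rho^{[0]}$ on $I_0$ has bounded condition number by \eqref{eq:local}, so this is bounded on $S$. Since $\Gamma^s_{G_{\partial\Lambda}}(a)=\rho^{is/2}a\rho^{-is/2}$, taking adjoints completes the proof.
\end{proof}

By \eqref{eq:local}, statement (ii) with $\delta=0$ holds for every injective PEPS, gapped or not. We now show that any $\delta>0$ suffices to reverse the implication.

\begin{Theo}\label{Theo:duality}
A translation invariant injective PEPS is gapped if and only if there are $C,\lambda,\delta>0$ such that, for every finite $12$-region $\Lambda\subset\mathbb Z^2$, the Hamiltonian $G_{\partial\Lambda}$ is $(C,\lambda)$-local and satisfies Theorem \ref{Theo:main}.(ii).
\end{Theo}

\begin{proof}
Necessity is Theorem \ref{Theo:main}. For sufficiency we follow the martingale method \cite{Nac,KL}, adding one vertex at a time.

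\medskip\noindent\textbf{Step I}: Let $a,b$ have norm one and act on legs of a $12$-region $\Lambda$ at distance $r$. Put $F(s)=[\Gamma^s(a^\dagger),\Gamma^{-s}(b)]$, where the evolution is generated by $G_{\partial\Lambda}$. The Lieb-Robinson bound for exponentially decaying interactions \cite{HK} gives $\|F(t)\|\le Ce^{C|t|-\eta r}$ for real $t$ and some $\eta>0$. By hypothesis, $F$ is bounded on the line $\im s=1+\delta$. The three lines theorem for $e^{-s^2}F(s)$ yields $\|F(i)\|\le Ce^{-\mu r}$ with $\mu=\eta\delta/(1+\delta)$.

The isometry $V_\Lambda\rho_{\partial\Lambda}^{-1/2}$ identifies $\Gamma^{-i}(b)$ with the restriction $\hat b$ of $\tilde b$ to $\cG_\Lambda$. Thus $\|[\hat a^\dagger,\hat b]\|\le Ce^{-\mu r}$.

\medskip\noindent\textbf{Step II}: Let $v,w\notin\Lambda$ be at distance $r>2$. On $\cG_\Lambda\otimes\cH_v\otimes\cH_w$, let $p$ and $q$ be the idempotents induced by projecting onto $\omega$ the edges that join $\Lambda$ to $v$ and to $w$. They commute and have bounded norms. Expanding them in products of single-leg operators, Step I gives $\|[p^\dagger,q]\|\le Ce^{-\mu r}$.

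Write $P_X$ for the ground space projection of a region $X$. The orthogonal projection onto the range of $p$ is
\[ P_{\Lambda v}=p\,(\one+p-p^\dagger)^{-1}, \]
so $\|[P_{\Lambda v},q]\|\le Ce^{-\mu r}$. If $\psi=q\psi$, then $P_{\Lambda v}\psi$ is therefore close to $qP_{\Lambda v}\psi$, which lies in the ranges of both $p$ and $q$. Hence
\[ \|P_{\Lambda v}P_{\Lambda w}-P_{\Lambda vw}\|\le Ce^{-\mu r}. \]

\medskip\noindent\textbf{Step III}: Let a vertical strip of width $r$ divide an L-shaped region into parts $A,B,C'$, with $B$ in the strip. Add to $B$ the nearest $i$ vertices of $A$ and the nearest $j$ vertices of $C'$ in lexicographic order. The result is a $12$-region, whose projection we call $P_{ij}$. By Step II, $P_{i+1,j}P_{i,j+1}$ is within $Ce^{-\mu r}$ of $P_{i+1,j+1}$. Multiplying on the left by $P_{|A|,j}$ and summing over $i$ gives
\[ \|P_{|A|,j}P_{0,j+1}-P_{|A|,j+1}\|\le C|A|e^{-\mu r}. \]
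Multiplying on the right by $P_{BC'}$ and summing over $j$, we obtain
\[ \|P_{AB}P_{BC'}-P_{ABC'}\|\le\varepsilon:=C|A||C'|e^{-\mu r}. \]
Any two projections satisfy $\|P+Q\|\le1+\|PQ\|$. Consequently
\begin{equation}\label{eq:two}
(\one-P_{AB})+(\one-P_{BC'})\ge(1-\varepsilon)(\one-P_{ABC'}).
\end{equation}

\medskip\noindent\textbf{Step IV}: Let $\gamma(n,n')$ be the least gap of an L-shaped region contained in an $n\times n'$ box, and suppose that $n\ge n'$ is large. In the middle third of the box choose $s=\lfloor\sqrt n/4\rfloor$ disjoint strips of width $\lfloor\sqrt n\rfloor$. For each of them $H_{AB}+H_{BC'}=H_{ABC'}+H_B$, and the terms $H_B$ add up to at most $H_{ABC'}$. Averaging \eqref{eq:two} over the strips gives
\[ \gamma(n,n')\ge\frac{1-Cn^4e^{-\mu\sqrt n}}{1+1/s}\;\gamma(\lceil2n/3\rceil,n'). \]
The same holds with the axes exchanged. We repeatedly shorten the longer side until both sides are bounded. The product of the resulting factors is bounded away from zero, which proves the theorem.
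\end{proof}

\section{Conclusion and final remarks}

We have shown that a spectral gap makes the boundary and entanglement Hamiltonians of a translation invariant injective PEPS exponentially local. This is the implication from bulk to boundary in the conjecture of \cite{CPSV}. We have also found a boundary condition equivalent to the gap. In it, the threshold $\lambda>8\Omega_0$ of \cite{PP} and the homogeneity assumption of \cite{KLP,PP} are replaced by a bound on complex time evolution that every gapped PEPS satisfies.

Some limitations should be pointed out. We do not know whether Theorem \ref{Theo:duality} holds with $\delta=0$, that is, whether exponential decay alone implies a gap. It does when the boundary interactions commute, since a single-leg operator then evolves only under the terms that touch it. Our gap hypothesis includes L-shaped regions, while \cite{PP} considers only rectangles. The concave corners are needed in Lemma \ref{Lemm:cover}. The rate $\lambda$ is not explicit, because Corollary \ref{Coro:uniform} rests on a compactness argument.

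Finally, injectivity cannot simply be dropped, since topological order produces non-local boundary Hamiltonians \cite{CPSV}. For MPO-injective PEPS one expects locality on the range of a global projection, as in \cite{KLP}. Our argument does not cover that case.

\end{document}
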